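# Hyperbolic equilibrium states and strong positive recurrence in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold of any dimension. We prove that convergence of entropy forces convergence of the sum of the positive Lyapunov exponents at every hyperbolic ergodic measure whose stable and unstable conditional measures do not lie locally in smooth hypersurfaces. We deduce that every entropy-hyperbolic diffeomorphism is strongly positively recurrent (SPR), and that a generic diffeomorphism of positive entropy is SPR if and only if its measures of maximal entropy are hyperbolic. For generic $C^\infty$ local diffeomorphisms, a phase transition of a Hölder potential requires a zero exponent, zero entropy, or the coexistence of finitely many phases.

## 1. Introduction

Bomfim and Carneiro [BC, Problem 1] ask which mechanisms produce phase transitions for local diffeomorphisms and Hölder potentials. For positively expansive maps they obtain a spectral gap when the equilibrium states have only positive Lyapunov exponents. Their argument rests on lower semicontinuity of the smallest exponent. When exponents of both signs occur, the smallest positive exponent has no such semicontinuity. This paper treats that case.

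Throughout, $M$ is a closed connected manifold of dimension $d$, $P(\phi)$ is the topological pressure, and $h(\mu)$ is the entropy. For diffeomorphisms, the spectral gap is expressed by the following notion of Buzzi, Crovisier and Sarig [BCS3].

Let $\Gamma(\chi,\varepsilon,K)$ be the Pesin block of points $x$ whose orbit carries a splitting $E^s\oplus E^u$ with
$$\|Df^j|E^s(f^nx)\|,\ \|Df^{-j}|E^u(f^nx)\|\le Ke^{-\chi j+\varepsilon|n|}\qquad(n\in\mathbb Z,\ j\ge0).$$
The map $f$ is **SPR for $\phi$** if there is $\chi>0$ such that for each $\varepsilon>0$ there are $K$, $\tau>0$ and $P_0<P(\phi)$ with
$$\nu\text{ ergodic},\quad h(\nu)+\textstyle\int\phi\,d\nu>P_0\quad\Longrightarrow\quad\nu(\Gamma(\chi,\varepsilon,K))>\tau .$$
"SPR" alone refers to $\phi=0$.

### Previous results

For $C^\infty$ surface diffeomorphisms of positive entropy, Buzzi, Crovisier and Sarig proved finiteness of the ergodic measures of maximal entropy [BCS1], entropic continuity of the exponents [BCS2], and SPR [BCS3]. There are extensions to potentials on surfaces [LuY] and to three-dimensional flows [BLY].

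In arbitrary dimension, the best general result I know is due to Burguet, Liao and Tong [BLT]; see Delplanque and Li [DL] for non-invertible maps of expanding type. In [BLT], entropic continuity and stable SPR are proved when the entropy exceeds the second largest of the numbers
$$\lim_n\tfrac1n\log\sup_M\|\wedge^qDf^n\|,\qquad 0\le q<d.$$
This is a global size condition. For $d\ge3$, a single sufficiently repelling fixed point violates it. The criterion below requires no comparison between entropy and derivatives.

### New results

For an ergodic measure $\mu$ with a positive exponent, let $\mu_x$ be its conditional measures on the unstable manifolds $W^u(x)$.

**Definition.** The measure $\mu$ is **$u$-planar** if, for almost every $x$, the support of $\mu_x$ is contained near $x$ in a $C^\infty$ hypersurface of $W^u(x)$. It is **$s$-planar** if it is $u$-planar for $f^{-1}$. It is **nondegenerate** if it is hyperbolic, has exponents of both signs, and is neither $u$-planar nor $s$-planar.

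Measures of zero entropy have Dirac conditional measures, so nondegenerate measures have positive entropy. On a surface, nondegeneracy is equivalent to positive entropy. In any dimension, a hyperbolic ergodic volume is nondegenerate.

**Theorem A.** *Let $f$ be a $C^\infty$ diffeomorphism. Let $\mu$ be a nondegenerate ergodic measure, or a countable convex combination of such measures. Suppose that the $\nu_k$ are ergodic, $\nu_k\to\mu$, and $h(\nu_k)\to h(\mu)$.*

*Then all components of $\mu$ have the same unstable dimension, and $\nu_k$ is hyperbolic with that unstable dimension for large $k$. The laws of $(x,E^u(x))$ and of $(x,E^s(x))$ under $\nu_k$ converge to those under $\mu$. In particular, the integrated sums of the positive exponents converge, and so do those of the negative exponents.*

Hyperbolicity and positive entropy alone do not suffice. Take the product of a cat map with the time-one map of a Hamiltonian surface flow having a saddle loop. Multiply Lebesgue measure by ergodic measures on closed orbits approaching the loop. These measures have constant entropy and two zero exponents, and they converge to a hyperbolic planar measure. See also [BLT, Proposition 1.1].

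**Theorem B.** *Let $f$ be a $C^\infty$ diffeomorphism and $\phi$ a Hölder potential whose ergodic equilibrium states are all nondegenerate. Then $f$ is SPR for $\phi$. Consequently:*

1. *There are finitely many ergodic equilibrium states. Up to a finite period, each is exponentially mixing for Hölder observables.*
2. *For every Hölder $\psi$, the function $t\mapsto P(\phi+t\psi)$ is, near $0$, the maximum of finitely many real-analytic functions. It is analytic near $0$ if $\phi$ has a unique equilibrium state.*

Let $h^k(f)$ be the supremum of the topological entropies of the images of $C^\infty$ maps $[0,1]^k\to M$. Buzzi [Bu2] introduced *entropy-hyperbolic* diffeomorphisms as the higher-dimensional analogue of surface diffeomorphisms of positive entropy. They satisfy
$$h^{u-1}(f)<h_{\rm top}(f),\qquad h^{s-1}(f^{-1})<h_{\rm top}(f)\tag{1}$$
for some $u,s\ge1$ with $u+s=d$.

**Corollary C.** *Every entropy-hyperbolic $C^\infty$ diffeomorphism is SPR. It has finitely many ergodic measures of maximal entropy, each exponentially mixing up to a period.*

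For generic maps, non-planarity is automatic.

**Theorem D.** *There is a residual set $\mathcal G$ of $C^\infty$ local diffeomorphisms of $M$ with the following property. Let $f\in\mathcal G$, and let $\phi$ be any Hölder potential whose ergodic equilibrium states have positive entropy and no zero exponent. Then conclusions 1 and 2 of Theorem B hold. If $f$ is invertible, it is SPR for $\phi$.*

*In particular, a generic $C^\infty$ diffeomorphism of positive entropy is SPR if and only if all its ergodic measures of maximal entropy are hyperbolic.*

This answers the problem of [BC] for generic $C^\infty$ maps. If $t\mapsto P(t\phi)$ is not analytic at $t_0$, then one of three things happens:

- an ergodic equilibrium state of $t_0\phi$ has a zero exponent;
- an ergodic equilibrium state of $t_0\phi$ has zero entropy;
- finitely many analytic branches of the pressure meet at $t_0$.

Finite smoothness, and the question of when equilibrium states are hyperbolic, are not addressed here.

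### Method

As in [BCS2], we lift measures to a Grassmann bundle. A loss of exponents then forces unstable discs of $\nu_k$ to be contracted in some direction for a positive proportion of the time. A variant of Yomdin's quantitative Sard theorem [Y1] places the images of the contracted points exponentially close to a few discs of lower dimension (§3). A non-planar measure gives these neighbourhoods exponentially small mass (§4). This produces a definite loss of entropy (§§5–6).

The argument of §4 is related to the decay estimates for self-similar measures in [KLW]. The use of normal forms to give unstable leaves an algebraic structure is familiar from measure rigidity; see [BEFR].

## 2. Notation and quoted results

Until §8, $f$ is a $C^\infty$ diffeomorphism. Embed $M$ in a Euclidean space and use the induced metric. Fix $\Lambda>0$ with $\|Df^{\pm1}\|\le e^\Lambda$. Put $d_n(x,y)=\max_{0\le j<n}|f^jx-f^jy|$, with open balls $B_n(x,\delta)$. Write $\mathcal N_\rho(S)$ for the open $\rho$-neighbourhood of $S$, and $\mathfrak m(A)=\min_{|w|=1}|Aw|$.

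A **$(k,r)$-disc** is a $C^r$ map from $[0,1]^k$ to a Euclidean space whose derivatives of orders $1,\dots,r$ have norm at most $1$. It need not be an immersion. We use the same symbol for its image. Sets defined below by a quantifier over polynomials, discs or hypersurfaces are analytic or coanalytic, hence measurable.

**(Y) Yomdin's reparametrization theorem** [Y2, G, Bu1]. For every $\varepsilon>0$ and every sufficiently large $r$ there are $\delta>0$ and $C_Y$ as follows. Let $\sigma$ be a $(k,r)$-disc in $M$, with $k\le d$. For all $x$ and $n$, the set $\sigma^{-1}B_n(x,\delta)$ is covered by the images of at most $C_Ye^{\varepsilon n}$ $C^r$ maps $\theta:[0,1]^k\to[0,1]^k$ such that $f^n\sigma\theta$ is a $(k,r)$-disc and $\|D(f^j\sigma\theta)\|\le1$ for $0\le j\le n$.

**(YG) The algebraic lemma** [G, Bur]. A compact semialgebraic subset of $[0,1]^k$ of dimension less than $k$ is covered by $(k-1,r)$-discs in $[0,1]^k$. Their number is bounded in terms of $k$, $r$ and the complexity of the set.

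**(U) Unstable partitions** [LS, LY]. Let $\mu$ be ergodic with $u\ge1$ positive exponents. Its unstable manifolds are injectively immersed $C^\infty$ manifolds. There is a measurable partition $\eta$ such that $f^{-1}\eta$ refines $\eta$ and, almost surely, $\eta(x)$ is a relatively compact neighbourhood of $x$ in $W^u(x)$. Its conditional measures $\mu_x$ satisfy
$$h(\mu)=\lim_{\gamma\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu_x(B^u_n(x,\gamma))\quad\text{a.e.},\tag{2}$$
where $B_n^u$ is the Bowen ball for the leaf metric. Almost surely, the germ of $\operatorname{supp}\mu_x$ at $x$ is equivariant and independent of $\eta$.

Put $\eta_j=f^{-j}\eta$. Modulo null sets, each atom of $\eta$ is a countable union of atoms of $\eta_j$. If the positive exponents exceed $2\chi>0$, then $f^{-j}(\eta(z))$ has leaf diameter at most $C(z)e^{-2\chi j}$. Successive return times to a set where $C$ is bounded have ratio tending to $1$, and the $\eta_j$ are nested. Hence, for almost every $y$,
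$$\operatorname{diam}^u\eta_j(y)\le e^{-\chi j}\quad\text{for all large }j.\tag{3}$$

**(NF) Normal forms** [KS, Corollary 2.4 and Theorem 2.5]. For such $\mu$ there are an integer $\ell_0$ and a measurable family of $C^\infty$ diffeomorphisms $H_z:W^u(z)\to\mathbb R^u$, defined on a union of leaves of full measure, such that $H_zf^{-j}H_{z'}^{-1}$ is polynomial of degree at most $\ell_0$ for all $j\ge0$ and $z'\in W^u(f^jz)$.

**(P) Lyapunov charts** [BP]. Suppose the exponents of an ergodic $\mu$ lie outside $[-2\chi,2\chi]$, and let $\varepsilon>0$. For almost every $y$ and all $n\ge n(y)$,
$$\max_{|j|\le n}|f^jx-f^jy|\le e^{-\varepsilon n}\quad\Longrightarrow\quad|x-y|\le e^{-\chi n}.\tag{4}$$
Indeed, the orbit segment of $x$ stays in the tempered charts along the orbit of $y$. There the displacement grows at rate at least $3\chi/2$ in one of the two time directions.

**(C) Coding** [BO, BS, Sa]; see also [ALP, BCS3]. A Hölder potential has at most countably many hyperbolic ergodic equilibrium states of positive entropy. Each has the form $\pi_*\bar\mu$, where $\pi:\Sigma\to M$ is a Hölder semiconjugacy from an irreducible countable Markov shift. The measure $\bar\mu$ has full support and local product structure. In particular, its conditional measure given the past has full support among the admissible futures. For every $\omega\in\Sigma$ there is a splitting $T_{\pi\omega}M=E^s\oplus E^u$, of constant dimensions, whose summands contract exponentially in forward and backward time respectively.

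## 3. Near-critical values

**Lemma 1.** *Let $\tau$ be a $(k,r)$-disc, with $k\ge1$ and $r\ge2$, and let $0<\rho<1$. The set $\{\tau(t):\mathfrak m(D\tau(t))\le\rho\}$ lies within distance $C\rho$ of a union of at most $C\rho^{-k/(r-1)}$ $(k-1,r)$-discs contained in $\tau$. The constant $C$ depends only on $r$ and the dimensions.*

*Proof.* Cut $[0,1]^k$ into at most $C\rho^{-k/(r-1)}$ closed cubes of side at most $\rho^{1/(r-1)}$. On one such cube $Q$, a Taylor polynomial $p$ of degree $r-1$ satisfies $\|D\tau-Dp\|\le C\rho$. Define
$$G(t)=I+\rho^{-2}Dp(t)^TDp(t).$$
If $t\in Q$ and $\mathfrak m(D\tau(t))\le\rho$, then $G(t)$ has an eigenvalue at most $C$. So, for a constant $c_0>0$, the point $t$ lies in one of the sets
$$T_i=\{t\in Q:(G(t)^{-1})_{ii}>c_0\},\qquad1\le i\le k.$$

The smooth vector field $w=G^{-1}e_i/(G^{-1})_{ii}$ has $i$-th coordinate $1$. On $T_i$ it satisfies
$$|w|^2+\rho^{-2}|Dp\,w|^2=\langle Gw,w\rangle=1/(G^{-1})_{ii}<1/c_0.$$
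Hence $|D\tau\,w|\le C\rho$ on $T_i$. An integral curve starting in $T_i$ reaches the boundary $\partial T_i$, taken in $\mathbb R^k$, within time $1$. Therefore $\tau(T_i)$ lies within $C\rho$ of $\tau(\partial T_i)$.

The set $\partial T_i$ is compact and semialgebraic, of dimension less than $k$ and of bounded complexity. Cover it using (YG), compose with $\tau$, and subdivide a bounded number of times. ∎

## 4. Non-planarity implies a power law

**Proposition 2.** *Let $\mu$ be ergodic with $u\ge1$ positive exponents, and not $u$-planar. For each $\beta>0$ there are a set $K$ with $\mu(K)>1-\beta$ and constants $\kappa>0$, $r_0$, $C$ such that, for almost every $z$,*
$$\mu_z(K\cap\mathcal N_\rho(\tau))\le C\rho^\kappa$$
*for all $\rho>0$ and all $(u-1,r_0)$-discs $\tau$ in $M$.*

*Proof.* Choose $\chi>0$ so that the positive exponents exceed $2\chi$. Put $a=\chi/(8\Lambda)$ and fix an integer $r_*\ge\max(2,1/a)$.

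There is $\ell_1$ such that the image of any polynomial map $\mathbb R^k\to\mathbb R^u$ of degree less than $r_*$, with $k<u$, lies in the zero set of a nonzero polynomial of degree at most $\ell_1$. Indeed, composition with the map has a kernel once $\binom{\ell_1+u}{u}>(r_*\ell_1+1)^{u-1}$. Put $\ell=\ell_0\ell_1$.

**Step 1: every algebraic hypersurface misses a definite mass.** We first show that, for almost every $z$, no nonzero polynomial $p$ has $p\circ H_z=0$ on $\operatorname{supp}\mu_z$.

If such a $p$ exists, choose it of least degree. Then $\nabla p$ is nonzero on a nonempty relatively open part of $H_z(\operatorname{supp}\mu_z)$. This part has positive measure, and near each of its points the support lies in a smooth hypersurface. If this happened for a set of $z$ of positive measure, equivariance and ergodicity would make $\mu$ $u$-planar.

Let $Y_N$ be the set of $z$ with the following property. For every nonzero polynomial $p$ of degree at most $\ell$, the atoms of $\eta_N$ at leaf distance more than $1/N$ from $\{p\circ H_z=0\}$ have total $\mu_z$-measure at least $1/N$.

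Almost every $z$ lies in $Y_N$ for all large $N$. To see this, fix $p_0$ of norm one. There is a leaf ball centred on $\operatorname{supp}\mu_z$ on which $p\circ H_z$ has no zero for any $p$ near $p_0$. By (3), the required property holds for all these $p$ once $N$ is large. Now use compactness of the unit sphere of polynomials.

Fix $N\ge2$ with $\mu(Y_N)>1-\beta/2$. Almost every point of $Y_N$ returns to $Y_N$ under $f^N$ with positive frequency. Thus there are $b>0$, $m_0$ and a set $K$ with $\mu(K)>1-\beta$ such that, for $y\in K$ and $m\ge m_0$,
$$\#\{i\in[m,2m):f^{iN}y\in Y_N\}\ge bm,\qquad\operatorname{diam}^u\eta_{mN}(y)\le e^{-\chi mN}.\tag{5}$$

**Step 2: iteration.** Fix a typical $z$. Let $Q\subset\eta(z)$ be an atom of $\eta_{mN}$, and let $Z=\{p\circ H_z=0\}$ with $p\ne0$ of degree at most $\ell_1$. We claim that, for large $m$,
$$\mu_z\{y\in K\cap Q:\operatorname{dist}^u(y,Z)\le e^{-3\Lambda mN}\}\le(1-1/N)^{bm}\mu_z(Q).\tag{6}$$

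For $m\le i<2m$, call an atom $Q'\subset Q$ of $\eta_{iN}$ *active* if $f^{iN}Q'$ contains a point $z'\in Y_N$. By (NF), $f^{iN}Z$ is the zero set of a nonzero polynomial of degree at most $\ell$ in the chart $H_{z'}$. So a proportion at least $1/N$ of an active $Q'$ consists of atoms of $\eta_{(i+1)N}$ whose $f^{iN}$-images are more than $1/N$ from $f^{iN}Z$. Delete these atoms at stage $i$. Their distance from $Z$ exceeds $e^{-2\Lambda mN}/N>e^{-3\Lambda mN}$.

Let $S_i\subset Q$ be the set not deleted before stage $i$. Let $a_i(y)$ be the number of stages before $i$ at which the atom of $y$ is active. Then
$$\int_{S_i}(1-1/N)^{-a_i}\,d\mu_z$$
is non-increasing in $i$, and it equals $\mu_z(Q)$ at $i=m$. The points counted in (6) lie in $S_{2m}$ and have $a_{2m}\ge bm$. This proves (6).

**Step 3: discs in $\mathbb R^u$.** Put $\xi=(H_z)_*(\mu_z|_K)$. In this step, multiplicative constants may depend on $z$, but exponents and orders of smoothness do not.

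For small $\rho$ take $m=\lfloor\log(1/\rho)/(4\Lambda N)\rfloor$. Then $e^{-3\Lambda mN}\ge\rho^{3/4}$, and $(1-1/N)^{bm}\le C\rho^\gamma$ for some $\gamma>0$. By (5), atoms $Q$ of $\eta_{mN}$ meeting $K$ satisfy $\operatorname{diam}H_zQ\le C\rho^{2a}$. The chart $H_z$ is bi-Lipschitz on compact sets. So (6) gives, for any fixed $C_1$ and small $\rho$,
$$\xi\big(H_zQ\cap\mathcal N_{C_1\rho}\{p=0\}\big)\le C\rho^\gamma\mu_z(Q)\qquad(p\ne0,\ \deg p\le\ell_1).\tag{7}$$

We show by induction on $k<u$ that there are $\kappa_k>0$ and $r(k)$ such that $\xi(\mathcal N_\rho(\tau))\le C\rho^{\kappa_k}$ for every $(k,r(k))$-disc $\tau$ in $\mathbb R^u$. For $k=0$, put the point in a hyperplane and sum (7) over $Q$.

Let $k\ge1$. Put $\alpha=\min(a,\gamma/(2u))$ and choose an integer
$$r(k)\ge\max\big(r_*,\ r(k-1),\ 1+2k/\kappa_{k-1}\big).$$
Cut $[0,1]^k$ into at most $C\rho^{-k\alpha}$ cubes of diameter at most $\rho^\alpha/2$. We treat two kinds of cubes.

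Suppose a cube $I$ contains a point where $\mathfrak m(D\tau)>\rho^\alpha$. Since $\|D^2\tau\|\le1$, we have $|\tau(t)-\tau(t')|\ge\frac12\rho^\alpha|t-t'|$ on $I$. For each atom $Q$ meeting $K$, the set of $t\in I$ with $\tau(t)\in\mathcal N_\rho(H_zQ)$ therefore has diameter at most $C\rho^{2a-\alpha}\le C\rho^a$. On that set, $\tau$ is within $C\rho^{ar_*}\le C\rho$ of a Taylor polynomial of degree less than $r_*$. The image of this polynomial lies in an algebraic hypersurface of degree at most $\ell_1$. Applying (7) and summing over $Q$ gives $\xi(\mathcal N_\rho(\tau(I)))\le C\rho^\gamma$. All cubes of this kind together contribute at most $C\rho^{\gamma/2}$.

On the remaining cubes, $\mathfrak m(D\tau)\le\rho^\alpha$ everywhere. By Lemma 1 at scale $\rho^\alpha$ and the induction hypothesis, they contribute at most
$$C\rho^{-\alpha k/(r(k)-1)}\rho^{\alpha\kappa_{k-1}}\le C\rho^{\alpha\kappa_{k-1}/2}.$$
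So we may take $\kappa_k=\frac12\min(\gamma,\alpha\kappa_{k-1})$.

**Step 4: discs in $M$.** The closure of $\eta(z)$ lies in a compact embedded piece of the leaf. So $H_z|_{\eta(z)}$ extends to a compactly supported smooth map $\Pi$ from the ambient Euclidean space to $\mathbb R^u$.

Put $r_0=r(u-1)$ and $\kappa=\kappa_{u-1}$. If $\tau$ is a $(u-1,r_0)$-disc in $M$, then $\Pi\tau$ splits into at most $C(z)$ such discs in $\mathbb R^u$. Also $\Pi(\mathcal N_\rho\tau)\subset\mathcal N_{C(z)\rho}(\Pi\tau)$. Step 3 gives the desired estimate with a finite constant depending on the atom $\eta(z)$. Finally, remove from $K$ the atoms on which this constant is very large, keeping $\mu(K)>1-\beta$. ∎

## 5. An entropy inequality

Fix $\varepsilon,r,\delta,C_Y$ as in (Y). Let $\nu$ be ergodic with $v\ge1$ positive exponents. A **leaf disc** is a $(v,r)$-disc that is a $C^r$ map into an unstable manifold of $\nu$.

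**Lemma 3.**

(a) *For $\nu$-almost every $x$ and every Borel $Y\subset W^u(x)$ with $\nu_x(Y)>0$, at least $e^{n(h(\nu)-2\varepsilon)}$ balls $B_n(\cdot,\delta)$ are needed to cover $Y$ when $n$ is large.*

(b) *Let $\mathcal R$ be a finite Borel partition whose atoms have $d_L$-diameter less than $\delta$. Let $w>0$ be a function constant on atoms. Suppose that*
$$\sum_{R\in\mathcal R:\ R\cap\sigma\ne\emptyset}w(R)\le1\quad\text{for every leaf disc }\sigma.$$
*Then*
$$Lh(\nu)\le-\int\log w\,d\nu+3\varepsilon L+\log C_Y.$$

*Proof.* (a) Shrink $Y$, keeping positive measure, so that it lies in one leaf disc $\sigma$. By (2), we may also assume that there are $\gamma,n_0$ with
$$\nu_x(B_n^u(y,\gamma))\le e^{-n(h(\nu)-\varepsilon/2)}\qquad(y\in Y,\ n\ge n_0).$$
By (Y) and subdivision, each set $\sigma\cap B_n(\cdot,\delta)$ is covered by $C(\gamma)e^{\varepsilon n}$ sets whose first $n$ iterates have leaf diameter less than $\gamma$. So each ball contains at most $C(\gamma)e^{-n(h(\nu)-3\varepsilon/2)}$ of the mass of $Y$. This proves (a).

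(b) Let $\sigma$ be a leaf disc. Consider the itineraries $(R_0,\dots,R_{m-1})$ of its points under $f^L$. For each $R_0$, (Y) covers $f^L(\sigma\cap R_0)$ by $C_Ye^{\varepsilon L}$ leaf discs. Induction on $m$ gives
$$\sum_{\text{itineraries}}\ \prod_{i<m}w(R_i)\le(C_Ye^{\varepsilon L})^m.\tag{8}$$

Let $J<\int\log w\,d\nu$. By Birkhoff's theorem for $f^L$, there is a set $Y$ of positive measure on which $\prod_{i<m}w(f^{iL}y)\ge e^{mJ}$ for all $m\ge m_0$. Choose a typical $x$ and a leaf disc $\sigma$ with $\nu_x(Y\cap\sigma)>0$.

By (8), the points of $Y\cap\sigma$ have at most $(C_Ye^{\varepsilon L-J})^m$ itineraries. Points with a common itinerary lie in one ball $B_{mL}(\cdot,\delta)$. Part (a) gives $L(h(\nu)-2\varepsilon)\le\log C_Y+\varepsilon L-J$. Let $J$ increase to $\int\log w\,d\nu$. ∎

## 6. Proof of Theorem A

It suffices to prove the conclusions along a further subsequence of any given subsequence. So assume that every $\nu_k$ has $v$ positive and $v'$ negative exponents. Since $h(\mu)>0$, Ruelle's inequality gives $v,v'\ge1$.

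Let $\hat\nu_k$ be the law of $(x,E^u(x))$ under $\nu_k$, on the compact bundle of tangent $v$-planes. We may assume that $\hat\nu_k\to\hat\mu$. The limit is $Df$-invariant and projects to $\mu$.

Let $\mu^0$ be a component of $\mu$ with positive weight, and let $u$ be its unstable dimension. Let $M_0$ be the invariant set of Lyapunov regular points that are generic for $\mu^0$. Then $\mu|_{M_0}$ is a positive multiple of $\mu^0$, with factor at most $1$. Define
$$\mathcal B=\big\{(x,V):x\in M_0,\text{ and either }v<u,\text{ or }v=u\text{ and }V\cap E^s(x)\ne0\big\}.$$

**Proposition 4.** $\hat\mu(\mathcal B)=0$.

*Proof.* Suppose that $\hat\mu(\mathcal B)=4\beta>0$. In particular $v\le u$. Choose constants in the following order.

- Take $\chi>0$ so that $\mu^0$ has no exponent in $[-2\chi,2\chi]$.
- Take $\eta$, $K\subset M_0$, $\kappa$ and $r_0$ from Proposition 2, applied to $\mu^0$ and $\beta$. Put $c=\kappa\chi/2$.
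- Take $0<\varepsilon<c\beta/(2d+12)$. Then $3\varepsilon<c$.
- Take $r\ge r_0$ large enough for (Y), with $d\chi/(r-1)\le\varepsilon$. Let $\delta,C_Y$ be given by (Y).

Below, $n$ is large, $L=2n+1$ and $\rho=e^{-\chi n}$. For each fixed $n$ we shall let $k\to\infty$. Constants $C$ do not depend on $n$ or $k$.

**Step 1: a fine partition.** Fix a finite partition $\mathcal P$ of diameter less than $\delta$ with $\mu$-null boundaries. Put $\mathcal P^L=\bigvee_{0\le j<L}f^{-j}\mathcal P$. For large $n$ we have $H_\mu(\mathcal P^L)\le L(h(\mu)+\varepsilon)$.

Cover $M$ by finitely many $(d,r)$-discs. By (Y) and subdivision, each atom of $\mathcal P^L$ is covered by $Ce^{\varepsilon L+d\varepsilon n}$ $d_L$-balls of radius $e^{-\varepsilon n}/4$. Enlarge the radii slightly to make the boundaries $\mu$-null. We obtain a finite refinement $\mathcal R$ of $\mathcal P^L$, with $\mu$-null boundaries, such that
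$$\operatorname{diam}_{d_L}R\le e^{-\varepsilon n}\quad(R\in\mathcal R),\qquad H_\mu(\mathcal R)\le L\big(h(\mu)+(d+3)\varepsilon\big).\tag{9}$$

**Step 2: an event of definite probability.** Let $G_n$ be the set of $y\in K$ that satisfy (4) and
$$\operatorname{diam}f^{-j}(\eta(y))\le\delta/4\quad\text{for all }j\ge\sqrt n.\tag{10}$$
For large $n$ we have $\mu^0(G_n)>1-\beta$. Call $R\in\mathcal R$ *good* if $\mu(R\cap f^{-n}G_n)>\beta\mu(R)$. The part of $f^{-n}G_n$ outside the good atoms has $\mu$-measure at most $\beta$.

Let $U_n$ be the open set of $(x,V)$ such that $x$ is interior to a good atom and, in the case $v=u$, also $\mathfrak m(Df^n|V)<\rho$. When $v=u$, almost every point of $\mathcal B$ satisfies this last inequality for all large $n$. Hence
$$\hat\mu(U_n)\ge4\beta-\beta-\beta-o(1)>\beta.$$
Let $A_k$ be the set of $\nu_k$-typical points $x$ with $(x,E^u(x))\in U_n$. Since $U_n$ is open, $\nu_k(A_k)>\beta$ for large $k$.

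**Step 3: on each leaf disc, this event meets little $\mu$-mass.** We claim that, for large $n$, for every $k$ and every leaf disc $\sigma$ of $\nu_k$,
$$\sum_{R:\ R\cap A_k\cap\sigma\ne\emptyset}\mu(R)\le e^{-cn}.\tag{11}$$

Let $E$ be the union of the sets $f^n(R)\cap G_n$ over the atoms in this sum. These atoms are good, so the sum is at most $\mu(E)/\beta\le\mu^0(E)/\beta$. We estimate $\mu^0(E)$ on each atom $\eta(z)$.

For $y\in E\cap\eta(z)$, choose $x_y\in A_k\cap\sigma$ in the same atom of $\mathcal R$ as $f^{-n}y$. By (9) and (4),
$$|f^nx_y-y|\le\rho.\tag{12}$$
By (9) and (10), any two of the points $x_y$ remain less than $\delta$ apart up to time $n-\sqrt n$. Sort them by their $\mathcal P$-itinerary during the remaining times before $n$. This covers them by at most $(\#\mathcal P)^{\sqrt n+1}$ balls $B_n(\cdot,\delta)$.

By (Y), the points $x_y$ are therefore covered by at most $e^{2\varepsilon n}$ maps $\sigma\theta$ such that $\|D(\sigma\theta)\|\le1$ and $\tau=f^n\sigma\theta$ is a $(v,r)$-disc.

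If $v<u$, each $\tau$ is a $(u-1,r)$-disc after adding dummy variables.

If $v=u$, write $x_y=\sigma\theta(t)$. The linear map $D(\sigma\theta)(t)$ has norm at most $1$ and takes values in the $u$-plane $E^u(x_y)$. Either it has a kernel or it maps onto that plane. In both cases
$$\mathfrak m(D\tau(t))\le\mathfrak m(Df^n|E^u(x_y))<\rho.$$
So Lemma 1 applies to the points $f^nx_y$, at a cost of $C\rho^{-u/(r-1)}\le Ce^{\varepsilon n}$ discs for each $\tau$.

In either case, (12) shows that $E\cap\eta(z)$ lies within $C\rho$ of at most $Ce^{3\varepsilon n}$ $(u-1,r)$-discs. Since $E\subset K$ and $r\ge r_0$, Proposition 2 gives
$$\mu^0_z(E)\le Ce^{3\varepsilon n}\rho^\kappa=Ce^{(3\varepsilon-2c)n}.$$
Integrating over $z$ and using $3\varepsilon<c$ proves (11).

**Step 4: loss of entropy.** Put $q(R)=\mu(R)$ if $\mu(R)>0$, and $q(R)=1/\#\mathcal R$ otherwise. Then $\sum_Rq(R)\le2$. Refine $\mathcal R$ by $A_k$ and set
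$$w=\tfrac13q(R)\ \text{ on }R\setminus A_k,\qquad w=\tfrac13e^{cn}q(R)\ \text{ on }R\cap A_k.$$
Atoms meeting $A_k$ are good, so they have $q(R)=\mu(R)$. By (11), $w$ satisfies the hypothesis of Lemma 3(b) for $\nu_k$. Thus, for large $k$,
$$Lh(\nu_k)\le-\sum_R\nu_k(R)\log q(R)-c\beta n+3\varepsilon L+\log(3C_Y).$$

As $k\to\infty$, the first term on the right tends to $H_\mu(\mathcal R)$, and $h(\nu_k)\to h(\mu)$. By (9),
$$c\beta n\le(d+6)\varepsilon(2n+1)+\log(3C_Y).$$
For large $n$ this contradicts the choice of $\varepsilon$. ∎

We now finish the proof of Theorem A. Proposition 4 gives $v\ge u$. Applied to $f^{-1}$, it gives $v'\ge d-u$. Since $v+v'\le d$, both are equalities. This holds for every component $\mu^0$, which proves the statements about dimensions and hyperbolicity.

Proposition 4 also gives $V\oplus E^s(x)=T_xM$ for $\hat\mu$-almost every $(x,V)$. By Oseledets' theorem, the distance from $Df^nV$ to $E^u(f^nx)$ tends to $0$. Since $\hat\mu$ is invariant, the distribution of this distance does not depend on $n$. So $V=E^u(x)$ almost surely. The same argument applies to $E^s$.

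Finally, the integrated sum of the positive exponents is the integral of the continuous function $\log|\det(Df|V)|$ against the law of $(x,E^u(x))$. The negative exponents are treated in the same way. ∎

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Call a sequence of ergodic measures *maximizing* if $h(\nu_k)+\int\phi\,d\nu_k\to P(\phi)$. Suppose such a sequence converges to $\mu$. Entropy is upper semicontinuous [N], so $\mu$ is an equilibrium state and $h(\nu_k)\to h(\mu)$. Its ergodic components are equilibrium states, and by (C) there are at most countably many. Thus Theorem A applies to every convergent maximizing sequence.

**A uniform bound on the exponents.** Suppose there were ergodic equilibrium states $\nu_k$ whose smallest positive exponents $\lambda_k$ tend to $0$. Pass to a subsequence converging to some $\mu$. By superadditivity and Theorem A, for every $n$,
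$$\frac1n\int\log\mathfrak m(Df^n|E^u)\,d\mu=\lim_k\frac1n\int\log\mathfrak m(Df^n|E^u)\,d\nu_k\le\lim_k\lambda_k=0.$$
As $n\to\infty$, the left side tends to the integral of the smallest positive exponent of $\mu$, which is positive. This is a contradiction. The same argument applies to $f^{-1}$. So there is $\chi>0$ such that no equilibrium state has an exponent in $[-3\chi,3\chi]$.

**The SPR property.** Fix $\varepsilon>0$. If the SPR condition fails for $(\chi,\varepsilon)$, there is a maximizing sequence $\nu_k\to\mu$ with
$$\nu_k(\Gamma(\chi,\varepsilon,k))\le1/4.\tag{13}$$
Choose $\zeta>0$ with $2\zeta(\Lambda+2\chi)\le\min(\chi,\varepsilon)$. Let $Y$ be the set of hyperbolic regular points at which
$$\|Df^N|E^s\|<e^{-2\chi N}\quad\text{and}\quad\|Df^{-N}|E^u\|<e^{-2\chi N}.$$
Fix $N$ so large that each inequality fails on a set of $\mu$-measure less than $\zeta/8$. Both are open conditions in the Grassmann bundles. Theorem A gives $\nu_k(M\setminus Y)<\zeta/4$ for large $k$.

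Apply the maximal ergodic inequality to $f^N$ and $f^{-N}$. On a set of $\nu_k$-measure at least $1/2$,
$$\#\{|i|\le m:f^{iN}x\notin Y\}\le2\zeta(m+1)\quad\text{for all }m\ge0.$$
For such $x$, cut the time interval $[n,n+j]$ at the multiples of $N$. This gives
$$\log\|Df^j|E^s(f^nx)\|\le-2\chi j+(\Lambda+2\chi)\big(2N+2\zeta(|n|+j+N)\big)\le-\chi j+\varepsilon|n|+C,$$
with $C$ independent of $k$. The same estimate holds for $Df^{-j}|E^u$. Hence $\nu_k(\Gamma(\chi,\varepsilon,e^C))\ge1/2$ for large $k$, contradicting (13).

**Consequences.** For small $\varepsilon$, nearby points of a Pesin block are homoclinically related. So the ergodic measures with $h(\nu)+\int\phi\,d\nu>P_0$ lie in finitely many Borel homoclinic classes, as in [BCS3, §1.4]. Let $X_1,\dots,X_m$ be those on which the pressure of $\phi$ equals $P(\phi)$. Then $f$ is SPR for $\phi$ on each $X_i$.

By [BCS3, Theorem G], each $X_i$ carries exactly one equilibrium state. It is Bernoulli up to a period $p$, and exponentially mixing if $p=1$. If $p>1$, apply the result to $f^p$ and $\sum_{j<p}\phi\circ f^j$, whose ergodic equilibrium states have the same conditional measures on leaves.

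The same theorem says that the pressure of $\phi+t\psi$ on $X_i$ is analytic for small $t$. For such $t$, $P(\phi+t\psi)$ is the maximum of these $m$ functions. If the equilibrium state is unique, then $m=1$. ∎

*Proof of Corollary C.* Let $\nu$ be ergodic with $v\ge1$ positive exponents. Lemma 3(a), with $\varepsilon\to0$, shows that every set of positive conditional measure has topological entropy at least $h(\nu)$. Hence $h(\nu)\le h^v(f)$, and $h(\nu)\le h^{v-1}(f)$ if $\nu$ is $u$-planar.

By (1), an ergodic measure of maximal entropy therefore has at least $u$ positive and at least $s$ negative exponents. Since $u+s=d$, it has exactly these numbers. By (1) again, it is neither $u$-planar nor $s$-planar. Apply Theorem B. ∎

## 8. Proof of Theorem D

Let $f$ be a $C^\infty$ local diffeomorphism and $p$ a hyperbolic periodic point of period $T$. Suppose the eigenvalues $\lambda_1,\dots,\lambda_d$ of $Df^T(p)$ are *multiplicatively independent*, meaning that $\lambda^\alpha\ne1$ for $\alpha\in\mathbb Z^d\setminus\{0\}$.

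Sternberg's theorem [St] then gives $C^\infty$ coordinates $y_i$ near $p$, real or in complex conjugate pairs, with $y_i\circ f^T=\lambda_iy_i$. The unstable coordinates on $W^u_{\rm loc}(p)$, and the stable coordinates on $W^s_{\rm loc}(p)$, are unique up to scalars.

A *homoclinic orbit* is a two-sided orbit, other than the orbit of $p$, that converges to the orbit of $p$ in both time directions. Consider the following condition on a compact invariant set $X$.

**(G)** Every hyperbolic periodic point in $X$ has multiplicatively independent eigenvalues. For every transverse homoclinic orbit in $X$, all unstable coordinates are nonzero on its backward tail, and all stable coordinates are nonzero on its forward tail.

**Lemma 5.** *Let $f$ be a diffeomorphism satisfying (G) on $X$. Let $\mu$ be a hyperbolic ergodic equilibrium state of a Hölder potential, with $h(\mu)>0$ and $\mu(X)=1$. Then $\mu$ is nondegenerate.*

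*Proof.* By Ruelle's inequality, $\mu$ has exponents of both signs. By symmetry, it suffices to exclude $u$-planarity. Use the coding (C), and note that $\pi(\Sigma)\subset\operatorname{supp}\mu\subset X$.

Suppose $\mu$ is $u$-planar. Choose a $\bar\mu$-typical $\omega$, put $x=\pi\omega$, and let $S\subset W^u(x)$ be a hypersurface containing $\operatorname{supp}\mu_x$ near $x$. For large $n$,
$$\omega'_i=\omega_i\text{ for all }i\le n\quad\Longrightarrow\quad\pi\omega'\in S.\tag{14}$$
Indeed, Hölder continuity gives $|f^{-j}\pi\omega'-f^{-j}x|\le C\vartheta^{n+j}$ for some $\vartheta<1$. So $\pi\omega'$ lies in a small neighbourhood of $x$ in $W^u_{\rm loc}(x)$, contained in $\eta(x)$. For conditionally almost every such $\omega'$ we have $\pi\omega'\in\operatorname{supp}\mu_x$. Full support and continuity extend this to all such $\omega'$.

Choose a periodic sequence $\bar p$, of period $T$, with $\bar p_0=\omega_n$. By the splitting in (C), $p=\pi\bar p$ is hyperbolic. Sequences homoclinic to the orbit of $\bar p$ are dense in $\Sigma$, and $\mu$ is not periodic. So one of them, $\bar q$, has $q=\pi\bar q$ outside the orbit of $p$. By the splitting in (C), the orbit of $q$ is a transverse homoclinic orbit.

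Take $l$ so large that sequences agreeing with $\bar p$ on $[-lT,lT]$ project into the linearizing chart. After a shift, assume that $\bar q_i=\bar p_i$ for $i\le lT$. Let $\omega^j$ follow $\omega$ up to time $n$, then follow $\bar p$ for $(l+j)T$ steps, and then continue as $\bar q_0\bar q_1\cdots$. Put $z_j=f^{n+lT}\pi\omega^j$.

The points $z_j,f^Tz_j,\dots,f^{jT}z_j$ lie in the chart, and $f^{jT}z_j\to q$. Let $y_1,\dots,y_u$ be the unstable coordinates, with multipliers $\lambda_i$ under $f^T$. These multipliers are multiplicatively independent, and
$$y_i(z_j)=\lambda_i^{-j}\big(y_i(q)+o(1)\big),\qquad y_i(q)\ne0.\tag{15}$$

The points $z_j$ converge, within the leaf $f^{n+lT}W^u(x)$, to a point $z_\infty\in W^s_{\rm loc}(p)$. At $z_\infty$, the summands of the splitting in (C) are the tangent spaces of this leaf and of $W^s_{\rm loc}(p)$. So these manifolds are transverse, and $y=(y_1,\dots,y_u)$ is a coordinate system on the leaf centred at $z_\infty$.

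By (14), there is a smooth function $g$ on the leaf, with $dg(z_\infty)\ne0$, that vanishes at $z_j$ for all large $j$. Let $\sum_\alpha c_\alpha y^\alpha$ be its Taylor series, and put
$$R=\max\{|\lambda^{-\alpha}|:c_\alpha\ne0\}.$$
Only finitely many $\alpha$ attain this maximum. Expanding $g$ to sufficiently high order and using (15), we get
$$0=R^{-j}g(z_j)=\sum_{|\lambda^{-\alpha}|=R}c_\alpha\,y(q)^\alpha\,(\lambda^{-\alpha}/R)^j+o(1).$$
The numbers $\lambda^{-\alpha}/R$ in this sum are distinct and have modulus one. So the Cesàro means of the squared modulus of the sum converge to $\sum|c_\alpha y(q)^\alpha|^2>0$. This is a contradiction. ∎

**Lemma 6.** *Condition (G) on $M$ holds for a residual set $\mathcal G$ of $C^\infty$ local diffeomorphisms.*

*Proof.* Hyperbolic periodic orbits and transverse homoclinic orbits have unique local continuations. By second countability, countably many continuations, each defined on an open set of maps, account for all of them. So it suffices to treat one continuation.

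Each relation $\lambda^\alpha=1$, for some ordering of the eigenvalues, defines a closed nowhere dense set of maps, because $Df^T(p)$ can be perturbed freely.

On an open dense set of maps, the eigenvalues are simple and there is no resonance within the unstable spectrum or within the stable spectrum. Locally these are finitely many conditions. On this set, the linearizing coordinates on the local invariant manifolds depend continuously on the map. So their non-vanishing along the homoclinic orbit $(q_n)$ is an open condition.

To prove density, index the orbit so that $q_0\in W^u_{\rm loc}(p)$ is not on the orbit of $p$, and $q_m\in W^s_{\rm loc}(p)$ for some $m>0$. The point $q_0$ is not periodic. So a small closed ball $B$ around it avoids the orbit of $p$ and every $q_n$ with $n\ne0$.

Arbitrarily close to $q_0$, choose two points:

- a point $q'\in W^u_{\rm loc}(p)$ with all unstable coordinates nonzero;
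- a point $q''$ such that $f^mq''\in W^s_{\rm loc}(p)$ has all stable coordinates nonzero.

Let $\Phi$ be a diffeomorphism close to the identity, supported in $B$, with $\Phi(q')=q''$. The map $f\circ\Phi$ agrees with $f$ near the orbit of $p$. Its continued homoclinic orbit has the past of $q'$ and the future of $q''$, as required. ∎

For invertible $f\in\mathcal G$, Theorem D now follows from Lemma 5 and Theorem B. Diffeomorphisms form an open set of local diffeomorphisms, so $\mathcal G$ is residual among them. For the converse in the last assertion, an ergodic measure of maximal entropy of an SPR map charges a Pesin block, and is therefore hyperbolic.

**Non-invertible maps.** Let $f\in\mathcal G$. We use the usual solenoid construction.

Embed $M\subset\mathbb R^{d'}\subset S^n$, with $n\ge2d'+2$, so that the normal bundle has a trivial summand $\mathbb R^{d'}$. Identify a closed tubular neighbourhood $\mathcal T$ with the unit normal disc bundle, with projection $\varpi$. For small $a>0$, the map $x\mapsto(f(x),ax)\in\mathcal T$ is an embedding. It is isotopic to the inclusion because $n\ge2d+2$.

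By isotopy extension and uniqueness of tubular neighbourhoods, there is a diffeomorphism $F$ of $S^n$ such that
$$F(x,w)=(f(x),\,ax+bO_xw)\quad\text{on }\mathcal T.$$
Here $0<b\ll a$, and the $O_x$ are isometries between the fibres.

The attractor $X=\bigcap_{j\ge0}F^j\mathcal T$ is the natural extension of $f$. The projection $\varpi$ induces a bijection of invariant measures that preserves ergodicity and entropy. The exponents of $F$ are those of $f$ together with negative fibre exponents. All of this persists under small perturbations of $F$ that keep $\varpi F=f\varpi$ on $\mathcal T$. These perturbations form a Baire space.

A generic such $F$ satisfies (G) on $X$. Its hyperbolic periodic orbits and transverse homoclinic orbits in $X$ correspond to those of $f$. The fibre eigenvalues can be perturbed freely, so joint multiplicative independence is generic. The coordinates belonging to eigenvalues of $f$ are lifts of those of $f$, so they are already nonzero where required. The remaining stable coordinates restrict to coordinates on each fibre near the periodic point. The perturbation in Lemma 6, with $\Phi$ moving points only along fibres, makes them nonzero.

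Extend $\phi\circ\varpi$ from $F(\mathcal T)$ to a Hölder function on $S^n$ that is a very negative constant outside $\mathcal T$. Every ergodic measure is either carried by $X$ or gives $\mathcal T$ measure zero. So the equilibrium states of the extension are exactly the lifts of those of $\phi$, and the pressures agree. The same holds for $\phi+t\psi$ with $t$ small, using any Hölder extension of $\psi\circ\varpi$.

By Lemma 5, the ergodic equilibrium states of the extension of $\phi$ are nondegenerate. Theorem B applies to $F$, and its conclusions 1 and 2 descend to $f$ through $\varpi$. ∎

## References

[ALP] E. Araujo, Y. Lima, M. Poletti, *Symbolic dynamics for nonuniformly hyperbolic maps with singularities in high dimension*, arXiv:2010.11808.

[BC] T. Bomfim, V. Carneiro, *Density of spectral gap property for positively expansive dynamics and smooth potentials, with applications to the phase transition problem*, arXiv:2505.23934.

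[BCS1] J. Buzzi, S. Crovisier, O. Sarig, *Measures of maximal entropy for surface diffeomorphisms*, Ann. of Math. 195 (2022).

[BCS2] J. Buzzi, S. Crovisier, O. Sarig, *Continuity properties of Lyapunov exponents for surface diffeomorphisms*, Invent. Math. 230 (2022).

[BCS3] J. Buzzi, S. Crovisier, O. Sarig, *Strong positive recurrence and exponential mixing for diffeomorphisms*, arXiv:2501.07455.

[BEFR] A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, *Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method*, arXiv:2502.14042.

[BLT] D. Burguet, G. Liao, Y. Tong, *Entropic continuity of Lyapunov exponents in arbitrary dimension*, arXiv:2611.34165.

[BLY] D. Burguet, C. Luo, D. Yang, *Effective SPR property for surface diffeomorphisms and three-dimensional vector fields*, arXiv:2512.03515.

[BO] S. Ben Ovadia, *Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds*, J. Mod. Dyn. 13 (2018).

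[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

[BS] J. Buzzi, O. Sarig, *Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps*, Ergodic Theory Dynam. Systems 23 (2003).

[Bu1] J. Buzzi, *Intrinsic ergodicity of smooth interval maps*, Israel J. Math. 100 (1997).

[Bu2] J. Buzzi, *Dimensional entropies and semi-uniform hyperbolicity*, arXiv:1102.0612.

[Bur] D. Burguet, *A proof of Yomdin–Gromov's algebraic lemma*, Israel J. Math. 168 (2008).

[DL] A. Delplanque, H. Li, *Strong positive recurrence for strongly entropy expanding maps*, arXiv:2610.29814.

[G] M. Gromov, *Entropy, homology and semialgebraic geometry*, Astérisque 145–146 (1987).

[KLW] D. Kleinbock, E. Lindenstrauss, B. Weiss, *On fractal measures and Diophantine approximation*, Selecta Math. 10 (2004).

[KS] B. Kalinin, V. Sadovskaya, *Normal forms for non-uniform contractions*, J. Mod. Dyn. 11 (2017); arXiv:1604.03963.

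[LS] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I, II*, Ann. of Math. 122 (1985).

[LuY] C. Luo, D. Yang, *Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms*, arXiv:2602.04275.

[N] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[Sa] O. Sarig, *Bernoulli equilibrium states for surface diffeomorphisms*, J. Mod. Dyn. 5 (2011).

[St] S. Sternberg, *On the structure of local homeomorphisms of Euclidean n-space II*, Amer. J. Math. 80 (1958).

[Y1] Y. Yomdin, *The geometry of critical and near-critical values of differentiable mappings*, Math. Ann. 264 (1983).

[Y2] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).
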